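\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\m}{\mathfrak m}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Sobolev instability of plane waves]
{Sobolev instability of plane waves for the nonlinear Schr\"odinger
equation above the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every plane wave of the cubic Schr\"odinger equation on
$\T^d$, $d\geq2$, is orbitally unstable in $H^s$ for every $s>1$.
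There are smooth solutions which start arbitrarily close to the plane
wave in $H^s$ and later have arbitrarily large $H^s$ norm. This was
known for $0<s<1$, and it is false for $s=1$ in the defocusing
two-dimensional case. A perturbation of size $\delta$ can be amplified
by any fixed factor in time $O(\delta^{-2s-2})$. The result holds for
all amplitudes and all power nonlinearities of either sign. As an
application, the constant states of the quantum Euler system are
unstable above the energy space.
\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{120mm}
{\small {\bf Key Words: Plane wave, Growth of Sobolev norms, Birkhoff
normal form}}\\
{\small {\bf AMS Classification:} 35Q55, 37K45, 37K55.}
\end{minipage}
\end{center}

\section{Introduction and Statement of Main Result}

This paper concerns the long time stability of plane waves of the
nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
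i\partial_tu+\Delta u=g(|u|^2)u,\qquad x\in\T^d=(\R/2\pi\Z)^d,\quad
d\geq2.
\end{equation}
The function $g$ is real, and the model case is the defocusing cubic
equation $g(y)=y$. For $\rho>0$ and $k_0\in\Z^d$, the plane wave
$\sqrt\rho\,e^{i(k_0\cdot x-(|k_0|^2+g(\rho))t)}$ solves \eqref{nls}
and stays on the circle
\[
\mathcal O=\big\{\sqrt\rho\,e^{i\vartheta}e^{ik_0\cdot x}:
\vartheta\in\R\big\}.
\]
It is orbitally stable in $H^s$ if solutions that start close to
$\mathcal O$ in $H^s$ remain close for all time. For the defocusing
cubic equation on $\T^2$, the conservation laws give orbital stability
in $H^1$. They give no control when $s>1$, because energy may move to
high frequencies.\vspace{0.2cm}

Such transfers of energy are the subject of Bourgain's problem
\cite{B} on the growth of Sobolev norms. Colliander, Keel, Staffilani,
Takaoka and Tao \cite{CKSTT} constructed, for each $s>1$, solutions of
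the cubic equation on $\T^2$ whose $H^s$ norm is arbitrarily small at
time zero and arbitrarily large later. Guardia and Kaloshin \cite{GK}
estimated the time needed, and other nonlinearities were treated in
\cite{HP,GHP}. These results concern the zero solution. Hani \cite{H}
called this behavior long-time strong instability, related it to the
existence of unbounded orbits, and raised the problem of proving it
near other solutions.\vspace{0.2cm}

Plane waves are the first case of that problem. Hani proved their
instability for $0<s<1$. Guardia, Hani, Haus, Maspero and Procesi
\cite{GHHMP} proved the instability of families of finite gap tori in
the same range. For $s>1$, Giuliani and Scandone \cite{GS} found
perturbations of a plane wave whose $H^s$ norm grows by an arbitrary
factor. Their perturbations have small amplitude but are not shown to
be small in $H^s$. In the opposite direction, Faou, Gauckler and
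Lubich \cite{FGL} proved that for almost every $\rho$, every $N$ and
all sufficiently large $s$, perturbations of size $\delta$ in $H^s$
remain $O(\delta)$ up to time $\delta^{-N}$. To our knowledge, orbital
stability of the defocusing plane waves has not been decided for any
$s>1$.\vspace{0.2cm}

The restriction $s<1$ has a simple origin. The cascade of \cite{CKSTT}
lives on a finite set $\Lambda\subset\Z^2$ made of rectangles. Suppose
that we place it on a dilate $P\Lambda$ with amplitude $\epsilon$.
Smallness in $H^s$ requires $\epsilon\lesssim P^{-s}$, so the cascade
evolves at the rate $\epsilon^2\lesssim P^{-2s}$. Near the plane wave
the linear frequencies are
\[
\sqrt{|k|^4+2b|k|^2}=|k|^2+b-\frac{b^2}{2|k|^2}+O(|k|^{-4}),\qquad
b=\rho g'(\rho).
\]
The third term puts every rectangle that can change the $H^s$ norm out
of resonance by an amount of order $P^{-2}$. When $s>1$ this is much
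larger than $\epsilon^2$, and the cascade is blocked.\vspace{0.2cm}

We restore the resonances by means of the initial data. For each
$n\in\Lambda$ we excite one more Fourier mode, which is orthogonal to
$n$ and does not depend on $P$. Together with the plane wave, it
creates a density modulation that is constant in the direction $n$.
This shifts the frequency of the mode $Pn$ relative to the other modes
of $P\Lambda$, by an amount comparable to the square of its amplitude.
Amplitudes of order $P^{-1}$ can therefore cancel all the defects, and
they cost only $O(P^{-1})$ in $H^s$. The new modes are much larger
than the cascade, so they must be controlled far beyond their own
nonlinear time $P^2$. We do this with a normal form whose order
depends on $s$. A lacunary choice of the new modes provides the
required nonresonance with no arithmetic condition on $\rho$.

The use of amplitudes as parameters for the frequencies comes from KAM
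theory, where it serves to avoid resonances; see \cite{KP,PP}. Our
coordinates near $\mathcal O$ are those of \cite{FGL}. Partial normal
forms in $\ell^1$ were combined with the cascade in
\cite{GK,GHHMP,GS}.\vspace{0.2cm}

We normalize the measure of $\T^d$ to be one and assume that $g$ is
real analytic near $\rho$, with
\begin{equation}\label{hyp}
g'(y)\neq0,\qquad (yg(y))''\neq0,\qquad (y^2g'(y))''\neq0
\qquad\text{at } y=\rho .
\end{equation}
This holds for every $\rho>0$ when $g(y)=\pm y^p$ with $p>0$ real.

\begin{theorem}\label{thm}
Let $d\geq2$, $s>1$, $\rho>0$, $k_0\in\Z^d$, and assume \eqref{hyp}.
For every $M\geq1$ there is a constant $C_M$, depending also on
$s,\rho,k_0$ and $g$, with the following property. For every
$0<\delta\leq1$, there is a smooth solution $u$ of \eqref{nls} on an
interval $[0,T]$, with $\|u\|_{L^2}^2=\rho$, such that
\begin{equation}\label{main}
\dist_{H^s}(u(0),\mathcal O)\leq\delta,\qquad
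\dist_{H^s}(u(T),\mathcal O)\geq M\delta,\qquad
T\leq C_M\delta^{-2s-2},
\end{equation}
and $\dist_{L^\infty}(u(t),\mathcal O)\leq\delta$ for $0\leq t\leq T$.
\end{theorem}

{\bf Remarks:}\vspace{0.1cm}

$\mathrm{i}).$ Given $\delta$ and $K\geq1$, take $M=K/\delta$. We
obtain a solution that starts within $\delta$ of $\mathcal O$ and
reaches the distance $K$. Thus every plane wave is strongly unstable
in $H^s$ in the sense of \cite{H}. Together with \cite{H}, this shows
that a plane wave of the defocusing cubic equation on $\T^2$ is
orbitally stable in $H^s$, $s>0$, if and only if $s=1$.\vspace{0.1cm}

$\mathrm{ii}).$ By the bound on $T$, the conclusion of \cite{FGL}
fails whenever $N>2s+2$. The regularity assumed there must therefore
grow at least linearly with $N$.\vspace{0.1cm}

$\mathrm{iii}).$ We do not estimate $C_M$ in terms of $M$, and the
theorem does not give a single orbit that is unbounded in
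$H^s$.\vspace{0.2cm}

Since our solutions stay away from zero, they also give solutions of
the quantum Euler system studied in \cite{GS},
\begin{equation}\label{qe}
\begin{cases}
\partial_t\varrho+\operatorname{div}(\varrho V)=0,\\
\partial_tV+V\cdot\nabla V+2\nabla g(\varrho)
=2\nabla\big(\Delta\sqrt\varrho/\sqrt\varrho\big).
\end{cases}
\end{equation}

\begin{corollary}[Instability of constant states]\label{cor}
Let $d,s,\rho,g$ be as in Theorem \ref{thm}. For all $\delta,K>0$,
there is a smooth solution of \eqref{qe} on some $[0,T]\times\T^d$
with $\varrho>0$ and $|\varrho-\rho|\leq\delta$, for which
$\|\varrho-\rho\|_{H^s}+\|V\|_{H^{s-1}}$ is at most $\delta$ at $t=0$
and at least $K$ at $t=T$.
\end{corollary}

We write $\Z^2_*=\Z^2\setminus\{0\}$ and identify a function of mean
zero with its sequence of Fourier coefficients. The space $\ell^2_s$
has the norm $\|z\|_s^2=\sum|k|^{2s}|z_k|^2$, and a sequence is smooth
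if it belongs to all these spaces. The rotation of $n$ by $\pi/2$ is
$n^\perp$. Constants denoted by $C$ or hidden in $\lesssim$ and
$O(\cdot)$ may depend on $s,\rho,g$ and $M$. They never depend on
$P,\epsilon$ or $\delta$.\vspace{0.2cm}

Section 2 introduces the coordinates and recalls the cascade. In
Section 3 we choose the auxiliary modes, construct the normal form and
adjust the frequencies. Section 4 compares the true solution with the
cascade and completes the proofs.

\section{Preliminary}

We first write \eqref{nls} near $\mathcal O$ as a Hamiltonian system
near an elliptic equilibrium. We then collect the estimates needed for
changes of variables, and put the result of \cite{CKSTT} in a
convenient form.

\subsection{The Hamiltonian near a plane wave}
Fix an integer
\begin{equation}\label{r}
r\geq5(s+1).
\end{equation}
Since $M$ is arbitrary, Theorem \ref{thm} is unaffected by
transformations that change $H^s$ distances and times by factors
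independent of $M$ and $\delta$. The Galilean transformation
$u\mapsto e^{i(k_0\cdot x-|k_0|^2t)}u(t,x-2tk_0)$ reduces it to
$k_0=0$. Using solutions that depend on two variables only, we may
take $d=2$. Finally, if $L$ is a positive integer and $u$ solves the
equation with nonlinearity $L^{-2}g$, then $u(L^2t,Lx)$ solves
\eqref{nls}. We may thus assume that
\begin{equation}\label{b}
b=\rho g'(\rho)\quad\text{satisfies}\quad 0<|b|\leq\frac1{4r}.
\end{equation}

Let $G'=g$. A function of mass $\rho$ near $\mathcal O$ can be written
as
\begin{equation}\label{red}
u=e^{i\vartheta}\big(\sqrt{\rho-\mu}+w\big),\qquad \int w=0,\qquad
\mu=\int|w|^2 .
\end{equation}
We have $\sum_k\Im(\bar u_k\,du_k)=\rho\,d\vartheta+\sum_{k\neq0}
\Im(\bar w_k\,dw_k)$. Hence \eqref{nls} reduces to
$i\dot w_k=\partial H/\partial\bar w_k$, where
\[
H(w)=\int\Big(|\nabla w|^2+G\big(|\sqrt{\rho-\mu}+w|^2\big)\Big)
-G(\rho),
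\]
and $\vartheta$ is recovered by an integration in time. Since
$(\sqrt\rho-\sqrt{\rho-\mu})^2\leq\mu$,
\begin{equation}\label{dist}
\|w\|_{H^s}\leq\dist_{H^s}(u,\mathcal O)\leq\sqrt2\,\|w\|_{H^s}.
\end{equation}

Write $G(|\sqrt\rho+w|^2)=\sum G_{pq}w^p\bar w^q$. The coefficients
$G_{pq}=G_{qp}$ are real, and \eqref{hyp} gives
\begin{equation}\label{G}
G_{21}=\tfrac12\sqrt\rho\,(yg)''(\rho)\neq0,\qquad
G_{22}=\tfrac14(y^2g')''(\rho)\neq0 .
\end{equation}
The first terms of the Taylor series $H=\sum_{h\geq2}H_h$ are
\begin{equation}\label{taylor}
\begin{split}
H_2&=\int\big(|\nabla w|^2+2b(\Re w)^2\big),\\
H_3&=\int\big(G_{21}|w|^2(w+\bar w)+G_{30}(w^3+\bar w^3)\big),\\
H_4&=\sum_{p+q=4}G_{pq}\int w^p\bar w^q+\beta\mu^2
+\beta'\mu\,\Re\int w^2,
\end{split}
\end{equation}
with real constants $\beta,\beta'$.

Put $\kappa_k=(1+2b|k|^{-2})^{-1/4}$ and
$\kappa_k^\pm=\frac12(\kappa_k\pm\kappa_k^{-1})$. The substitution
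\begin{equation}\label{bog}
w_k=\kappa_k^+z_k+\kappa_k^-\bar z_{-k}
\end{equation}
applies the Fourier multiplier $\kappa$ to the real part of $z$ and
$\kappa^{-1}$ to its imaginary part, so it is symplectic. It and its
inverse have norm at most $2$ on $\ell^1$ and on $\ell^2_s$. Moreover
$\kappa_k^+=1+O(|k|^{-2})$ and $\kappa_k^-=O(|k|^{-2})$. From now on
we regard $H$ as a function of $z$. Then
\begin{equation}\label{Omega}
H_2=\sum_{k\in\Z^2_*}\Omega(k)|z_k|^2,\qquad
\Omega(k)=\sqrt{|k|^4+2b|k|^2}=|k|^2+b-f(k).
\end{equation}
Here $f(k)=b^2/(|k|^2+b+\Omega(k))$ is a strictly decreasing function
of $|k|$, and
\begin{equation}\label{f}
\frac{b^2}{3|k|^2}\leq f(k)\leq\frac{b^2}{|k|^2},\qquad
\lim_{k\to\infty}|k|^2f(k)=\frac{b^2}2 .
\end{equation}

\subsection{Polynomials and Lie transforms}
We use the class of polynomials of \cite{FG}. Write $z^{+1}_k=z_k$ and
$z^{-1}_k=\bar z_k$. A \emph{monomial} will always mean a product
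\[
\m=z_{k_1}^{\sigma_1}\cdots z_{k_h}^{\sigma_h},\qquad
k_j\in\Z^2_*,\quad\sigma_j=\pm1,\quad\sum_j\sigma_jk_j=0 .
\]
The last condition is conservation of momentum. The \emph{divisor} of
$\m$ is $D(\m)=\sum\sigma_j\Omega(k_j)$. Let $\mathcal P_h$ be the
space of real valued sums of monomials of degree $h$, taken over
ordered $h$-tuples with bounded symmetric coefficients. The norm
$\|F\|$ is the supremum of the moduli of these coefficients.
Analyticity of $G$ gives $H_h\in\mathcal P_h$ and $\|H_h\|\leq C^h$
for $h\geq3$.

The Poisson bracket is
\[
\{F,F'\}=\frac1i\sum_k\Big(\frac{\partial F}{\partial z_k}
\frac{\partial F'}{\partial\bar z_k}
-\frac{\partial F}{\partial\bar z_k}
\frac{\partial F'}{\partial z_k}\Big),\qquad\text{so that}\qquad
\{H_2,\m\}=iD(\m)\m .
\]
In a monomial, each $\sigma_jk_j$ is determined by the other factors.
This and Young's inequality give, for $F\in\mathcal P_h$,
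$F'\in\mathcal P_{h'}$ and $s'\geq0$,
\begin{equation}\label{poly}
\begin{split}
\|\partial_{\bar z}F(z)\|_{\ell^1}
&\leq h2^{h-1}\|F\|\,\|z\|_{\ell^1}^{h-1},\\
\|\partial_{\bar z}F(z)\|_{s'}
&\leq h^{s'+2}2^{h-1}\|F\|\,\|z\|_{\ell^1}^{h-2}\|z\|_{s'},\\
\|\{F,F'\}\|&\leq2hh'\|F\|\,\|F'\| .
\end{split}
\end{equation}
The first two bounds also hold in multilinear form. Consequently, if
$F=\sum_{j\geq3}F_j$ with $F_j\in\mathcal P_j$ and $\|F_j\|\leq A^j$,
the Hamiltonian $H_2+F$ has a local flow on smooth sequences in a ball
of $\ell^1$ whose radius depends only on $A$. By Gronwall's
inequality, a solution continues and remains smooth as long as it
stays in that ball.

\begin{lemma}\label{lie}
Let $F$ be as above and let $h\geq3$. Suppose that $\chi$ and
$\{H_2,\chi\}$ belong to $\mathcal P_h$ and have norm at most $A$.
There are $c,C>0$ depending only on $A,h,s$ such that the time one
flow $\Phi_\chi$ of $\chi$ is defined for $\|z\|_{\ell^1}<c$, is
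symplectic, preserves smoothness, and satisfies
\begin{equation}\label{near}
\|\Phi_\chi(z)-z\|_X\leq C\|z\|_{\ell^1}\|z\|_X,\qquad
X=\ell^1,\ \ell^2_s .
\end{equation}
Moreover $(H_2+F)\circ\Phi_\chi=H_2+\sum_{j\geq3}\widetilde F_j$,
where $\|\widetilde F_j\|\leq C^j$, $\widetilde F_j=F_j$ for $j<h$,
and $\widetilde F_h=F_h+\{H_2,\chi\}$.
\end{lemma}

\begin{proof}
The assertions on the flow follow from \eqref{poly} and Gronwall's
inequality. With $\mathcal L=\{\cdot,\chi\}$, the Lie series reads
\[
(H_2+F)\circ\Phi_\chi=H_2+\sum_{n\geq0}\frac{\mathcal L^nF}{n!}
+\sum_{n\geq0}\frac{\mathcal L^n\{H_2,\chi\}}{(n+1)!}.
\]
The term $\mathcal L^nF_j/n!$ has degree $j+n(h-2)\geq j+n$. By
\eqref{poly}, its norm is at most
$(2h^2A)^n\binom{j+n-1}{n}A^j\leq C^{j+n}$. The last sum is estimated
in the same way. Collecting the terms of each degree proves the lemma.
\end{proof}

\subsection{The resonant cascade}
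A quadruple $(p_1,p_2,p_3,p_4)$ of points of $\Z^2$ is \emph{resonant}
if
\[
p_1-p_2+p_3-p_4=0,\qquad |p_1|^2-|p_2|^2+|p_3|^2-|p_4|^2=0 .
\]
These are the rectangles, possibly degenerate. A set $\Lambda$ is
\emph{closed} if it contains the fourth point of every resonant
quadruple having three entries in $\Lambda$. The following is the
construction of \cite[Section 2, Propositions 2.1 and 2.2]{CKSTT}.

\begin{theorem}[\cite{CKSTT}]\label{ck}
Let $s>1$ and $M'\geq1$. There are a finite closed set
$\Lambda\subset\Z^2$, a time $T_0>0$ and a solution
$(a_n)_{n\in\Lambda}$ of
\begin{equation}\label{res}
-i\dot a_n=-|a_n|^2a_n+
\sum_{\substack{(p_1,p_2,p_3,n)\in\Lambda^4\ \mathrm{resonant}\\
p_1,p_3\neq n}}a_{p_1}\bar a_{p_2}a_{p_3}
\end{equation}
such that $\|a(T_0)\|_s>M'\|a(0)\|_s>0$.
\end{theorem}

With $G_{22}$ and $\beta$ as in \eqref{taylor}, define
\[
Q(a)=G_{22}\sum_{(p_1,\dots,p_4)\in\Lambda^4\ \mathrm{resonant}}
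a_{p_1}\bar a_{p_2}a_{p_3}\bar a_{p_4}
+\beta\Big(\sum_{n\in\Lambda}|a_n|^2\Big)^2 .
\]
The next lemma puts $\Lambda$ in general position with respect to the
origin. Conditions excluding right triangles with a vertex at the
origin also occur in \cite{H}.

\begin{lemma}\label{cascade}
Let $s>1$ and $M'\geq1$. There is a closed set
$\Lambda=\{n_1,\dots,n_J\}\subset\Z^2_*$ such that
\begin{equation}\label{gen}
n\cdot n'\neq0,\qquad n\cdot(n-n')\neq0,\qquad n^\perp\cdot n'\neq0
\end{equation}
for all distinct $n,n'\in\Lambda$, and there is a solution of
$i\dot a=\partial_{\bar a}Q(a)$ on an interval $[0,T_0]$ with
$\|a(0)\|_s=1$ and $\|a(T_0)\|_s\geq M'$.
\end{lemma}

\begin{proof}
Start from Theorem \ref{ck} and translate $\Lambda$ by $\xi\in\R^2$.
Each expression in \eqref{gen}, and each $|n|^2$, becomes a nonzero
polynomial in $\xi$. Choose a rational $\xi$ at which none of them
vanishes, so small that the strict inequality in Theorem \ref{ck}
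persists. Then dilate the set so that it lies in $\Z^2$. Translations
and dilations preserve rectangles, hence closedness and the system
\eqref{res}.

The derivative $\partial Q/\partial\bar a_n$ equals $2G_{22}$ times
the right side of \eqref{res}, plus a real constant times
$a_n\sum_p|a_p|^2$. The sum $\sum_p|a_p|^2$ is conserved and
$G_{22}\neq0$. Thus a solution of \eqref{res} gives a solution for $Q$
after a rescaling of time, a complex conjugation if $G_{22}>0$, and
multiplication by a common phase. The symmetry
$a\mapsto\lambda a(\lambda^2t)$ gives the normalization.
\end{proof}

\section{Normal form and restoration of the resonances}

Fix $\Lambda$ as in Lemma \ref{cascade}, and let $P$ be a large
integer. We divide $\Z^2_*$ into three parts: a set
$\mathcal A=\{e_1,\dots,e_J\}$ of \emph{auxiliary} modes, to be chosen
independently of $P$; the set $P\Lambda$; and the remaining modes,
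which we call \emph{exterior}. Put
\[
I_j=|z_{e_j}|^2,\qquad v_n=z_{Pn}\quad(n\in\Lambda).
\]
A monomial has \emph{type} $(l,m)$ if it has $l$ factors with index in
$P\Lambda$ and $m$ factors with exterior index, counted with
multiplicity. It is \emph{negligible} if
\begin{equation}\label{negl}
l\geq5,\qquad\text{or}\qquad m=2,\ l\geq2,\qquad\text{or}\qquad
m\geq3 .
\end{equation}
It is \emph{normal} if it is a product of factors $I_j$ and at most
one further factor. That factor must be either $|z_k|^2$ with
$k\notin\mathcal A$, or $v_{p_1}\bar v_{p_2}v_{p_3}\bar v_{p_4}$ with
$(p_1,\dots,p_4)$ resonant.

\begin{proposition}\label{nf}
One can choose $\mathcal A$ and $c_0>0$ so that, for all sufficiently
large $P$, there is a symplectic map $\Phi$ on
$\{\|z\|_{\ell^1}<c_0\}$ which preserves smoothness and satisfies
\begin{equation}\label{equiv}
\tfrac12\|z\|_X\leq\|\Phi(z)\|_X\leq2\|z\|_X,\qquad
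X=\ell^1,\ \ell^2_s,
\end{equation}
and
\begin{equation}\label{normal}
H\circ\Phi=E(I)+\sum_{k\notin\mathcal A}\omega_k(I)|z_k|^2
+Z(I,v)+U(z)+R(z).
\end{equation}
The terms have the following properties.\vspace{0.1cm}

$\bullet$ $E$, $\omega_k-\Omega(k)$ and $Z$ are real polynomials of
degree at most $r$, with coefficients bounded uniformly in $k$ and
$P$. Also $\omega_k(0)=\Omega(k)$, and $Z$ consists of normal
monomials of type $(4,0)$.\vspace{0.1cm}

$\bullet$ $U$ consists of negligible monomials of degree at most $r$,
with uniformly bounded coefficients. The series $R=\sum_{h>r}R_h$
satisfies $\|R_h\|\leq C^h$, and
$\|\partial_{\bar z}R(z)\|_{\ell^1}\lesssim\|z\|_{\ell^1}^r$.
\vspace{0.1cm}

$\bullet$ The coefficients of $Z(0,\cdot)$ converge to those of $Q$ as
$P\to\infty$.\vspace{0.1cm}

$\bullet$ There are $I^*\in(0,\infty)^J$ and $\theta\in\R$, depending
on $P$, with $|I^*|\lesssim P^{-2}$ and
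\begin{equation}\label{tune}
\omega_{Pn}(I^*)=P^2|n|^2+\theta\qquad\text{for all }n\in\Lambda .
\end{equation}
\end{proposition}

\begin{remark}
The identity \eqref{tune} is exact. At $I=I^*$, every rectangle in
$P\Lambda$ is again a resonance, however small the amplitude of the
cascade may be.
\end{remark}

\begin{remark}
The type of a monomial ignores its auxiliary factors. These have size
$P^{-1}$, and $r$ of them are needed before a term is small enough to
be left in $R$.
\end{remark}

We begin by choosing the auxiliary modes in the form
\[
e_j=q_jn_j^\perp ,\qquad q_j\ \text{a positive integer}.
\]
Take $q_1=1$. Suppose that $e_1,\dots,e_{j-1}$ have been chosen, and
consider the finitely many numbers
\begin{equation}\label{finite}
\sum_{j'<j}\nu_{j'}f(e_{j'})\pm f(k),\qquad
\nu_{j'}\in\Z,\quad\sum_{j'<j}|\nu_{j'}|\leq r,\quad
0<|k|\leq3|e_{j-1}| .
\end{equation}
Let $\eta_j$ be the least modulus of a nonzero number of this form.
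Choose $q_j$ so large that
\begin{equation}\label{q}
q_j>(10r|e_{j-1}|)^2,\qquad (r+4)b^2|e_j|^{-2}<\eta_j .
\end{equation}
In particular $|e_j|\geq10r|e_{j-1}|$. For $\nu\in\Z^J$ put
\[
\pi(\nu)=\sum_j\nu_je_j,\qquad\phi(\nu)=\sum_j\nu_jf(e_j).
\]

\begin{lemma}\label{low}
Let $\nu\in\Z^J$ and $0<\sum|\nu_j|\leq r$. Then $\phi(\nu)\neq0$.
Moreover, $\nu$ has exactly one nonzero entry in each of the following
cases, where $\sigma,\sigma'=\pm1$.

$(\mathrm i)$ $\phi(\nu)=\sigma f(k)$ for some $k\in\Z^2_*$.

$(\mathrm{ii})$ $\phi(\nu)=\sigma f(k)+\sigma'f(k')$ and
$\pi(\nu)=\sigma k+\sigma'k'$ for some
$k,k'\in\Z^2_*\setminus\mathcal A$.
\end{lemma}

\begin{proof}
Let $j_0$ and $j$ be the least and the greatest index in the support
of $\nu$. By \eqref{f} and lacunarity,
\begin{equation}\label{phi}
|\phi(\nu)|\geq\frac{b^2}{|e_{j_0}|^2}
\Big(\frac13-\frac1{100r}\Big)\geq\frac{b^2}{4|e_{j_0}|^2}.
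\end{equation}
This proves the first assertion. Suppose now that $j_0<j$.

In case (i), \eqref{f} and \eqref{phi} give $|k|\leq3|e_{j-1}|$. Hence
$\nu_jf(e_j)$ is a number of the form \eqref{finite}. It is nonzero,
and its modulus is less than $\eta_j$ by \eqref{q}. This is
impossible.

In case (ii), we may assume that $|k'|\leq|k|$. Then \eqref{f} and
\eqref{phi} give $|k'|\leq3|e_{j-1}|$. The relation for $\pi(\nu)$
yields
\[
k=\sigma\nu_je_j+\xi,\qquad\xi\in\Z^2,\qquad
|\xi|\leq(r+3)|e_{j-1}|\leq\tfrac12|e_j| .
\]
In particular $f(k)\leq4b^2|e_j|^{-2}$. The number
$\nu_jf(e_j)-\sigma f(k)$ is of the form \eqref{finite} and has
modulus less than $\eta_j$, so it vanishes. Thus $\sigma\nu_j\geq1$
and $|k|\leq|e_j|$. Since $|k|\geq(|\nu_j|-\frac12)|e_j|$, we get
$\sigma\nu_j=1$, and then $|k|=|e_j|$. It follows that
$|\xi|^2=-2e_j\cdot\xi$ is divisible by $q_j$. But $|\xi|^2<q_j$ by
\eqref{q}. Hence $\xi=0$ and $k=e_j$, a contradiction.
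\end{proof}

\begin{lemma}\label{div}
There is $c>0$ such that, for all sufficiently large $P$, every
monomial of degree at most $r$ which is neither normal nor negligible
satisfies $|D(\m)|\geq c$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such monomials with $P\to\infty$ and
$D(\m)\to0$. By \eqref{Omega},
\[
D(\m)=\mathcal E+b\mathcal N-\mathcal F,\qquad
\mathcal E=\sum\sigma_j|k_j|^2,\quad
\mathcal N=\sum\sigma_j,\quad
\mathcal F=\sum\sigma_jf(k_j).
\]
The numbers $\mathcal E$ and $\mathcal N$ are integers. By \eqref{b}
and \eqref{f}, $|b\mathcal N|\leq\frac14$ and
$|\mathcal F|\leq|b|/4$. Therefore, far enough in the sequence,
\begin{equation}\label{three}
\mathcal E=0,\qquad\mathcal N=0,\qquad\mathcal F\to0 .
\end{equation}

Let $\nu_j$ be the exponent of $z_{e_j}$ in $\m$ minus that of
$\bar z_{e_j}$. Write the exterior factors as $z_k^{-\sigma}$ and, if
there are two, $z_{k'}^{-\sigma'}$. After passing to a subsequence,
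$\nu$, the type $(l,m)$, all signs, and the points of $\Lambda$ that
occur in $\m$ are fixed. We may also assume that each exterior index
is constant or tends to infinity.\vspace{0.1cm}

$\bullet$ Case 1: $\nu=0$. The auxiliary factors form a product of
$I_j$'s. Since $\mathcal N=0$, half of the remaining $l+m$ factors are
conjugated. As $\m$ is not negligible, $l+m\in\{0,2,4\}$. If
$l+m\leq2$, conservation of momentum shows that $\m$ is normal. If
$l+m=4$, the four indices form a resonant quadruple, and the type is
$(4,0)$ or $(3,1)$. In the first case $\m$ is normal. The second case
cannot occur, because $P\Lambda$ is closed.\vspace{0.1cm}

Suppose from now on that $\nu\neq0$. Letting $P\to\infty$ in
\eqref{three}, we see that $\phi(\nu)$ is the sum of the terms
$\sigma f(k)$ over the constant exterior indices. By Lemma \ref{low},
there is at least one such index.\vspace{0.1cm}

$\bullet$ Case 2: there are two constant exterior indices $k,k'$. Here
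$l\leq1$, and conservation of momentum forces $l=0$. By Lemma
\ref{low}\,(ii), $\nu$ has a single nonzero entry $\nu_j$. The
relation $\mathcal N=0$ gives $\nu_j=\sigma+\sigma'$, so
$\sigma=\sigma'$ and $\nu_j=2\sigma$. Conservation of momentum and
$\mathcal E=0$ now read
\[
k+k'=2e_j,\qquad |k|^2+|k'|^2=2|e_j|^2 .
\]
Hence $k=k'=e_j$, which is not exterior.\vspace{0.1cm}

$\bullet$ Case 3: there is exactly one constant exterior index $k$. By
Lemma \ref{low}\,(i), $\nu$ has a single nonzero entry $\nu_j$, and
\begin{equation}\label{one}
\nu_jf(e_j)=\sigma f(k).
\end{equation}
Thus $\sigma\nu_j\geq1$ and $|k|\leq|e_j|$.

If $m=1$, conservation of momentum has the form
$Pp+\nu_je_j=\sigma k$ with a fixed $p\in\Z^2$. Then $p=0$ and
$k=|\nu_j|e_j$, so $k=e_j$, which is not exterior.

If $m=2$, the other exterior index $k'$ tends to infinity, and
conservation of momentum forces $l=1$. Conjugating $\m$ if necessary,
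we assume that the corresponding factor is $z_{Pn}$. Then
\[
\sigma'k'=Pn+\xi,\qquad\xi=\nu_je_j-\sigma k,
\]
and $\mathcal E=0$ becomes
\[
P^2|n|^2+\nu_j|e_j|^2=\sigma|k|^2+\sigma'|Pn+\xi|^2 .
\]
This holds for infinitely many $P$. Comparing coefficients gives
$\sigma'=1$ and $|\xi|^2=\nu_j|e_j|^2-\sigma|k|^2$. Now $\mathcal N=0$
gives $\nu_j=\sigma$, and \eqref{one} gives $|k|=|e_j|$. Therefore
$\xi=0$ and $k'=Pn$, which is not exterior.\vspace{0.1cm}

Every case leads to a contradiction, and the lemma follows.
\end{proof}

We now prove Proposition \ref{nf} in four steps.\vspace{0.2cm}

{\bf Step 1.} \emph{Construction of $\Phi$.} We treat the degrees
$h=3,\dots,r$ in turn. Let $\sum c_\m\m$ be the part of degree $h$ of
the current Hamiltonian that is neither normal nor negligible. Put
\[
\chi_h=\sum\frac{ic_\m}{D(\m)}\,\m,\qquad\text{so that}\qquad
\{H_2,\chi_h\}=-\sum c_\m\m .
\]
The polynomial $\chi_h$ is real. By Lemma \ref{div}, its norm is
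bounded uniformly in $P$. By Lemma \ref{lie}, composition with
$\Phi_{\chi_h}$ removes $\sum c_\m\m$. It changes no other term of
degree at most $h$, and it keeps the bounds on the higher terms
uniform in $P$. Set
$\Phi=\Phi_{\chi_3}\circ\cdots\circ\Phi_{\chi_r}$. For small $c_0$,
\eqref{near} gives \eqref{equiv}. Grouping the normal monomials, we
obtain \eqref{normal} and the first two properties.

For the other two properties we need the quartic coefficients. There
are no normal cubic monomials. Write $H_3=H_3'+H_3''$, where $H_3''$
is the negligible part. All three factors of a monomial in $H_3''$ are
exterior. After the first transformation, the quartic part is
\[
H_4+\tfrac12\{H_3',\chi_3\}+\{H_3'',\chi_3\}.
\]
Each monomial of the last bracket has at least two exterior factors,
and the later transformations do not change normal quartic terms. Thus
the normal quartic terms of type $(l,0)$ in \eqref{normal} are those
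of
\begin{equation}\label{quartic}
H_4+\frac12\sum_{\m,\m'}c_\m c_{\m'}\frac{i}{D(\m')}\{\m,\m'\},
\qquad\text{where } H_3'=\sum_\m c_\m\m .
\end{equation}
A given quartic monomial arises from only boundedly many pairs
$(\m,\m')$. Indeed, two of its factors come from $\m$ and two from
$\m'$, and the third factors are then determined up to a choice of
sign.\vspace{0.2cm}

{\bf Step 2.} \emph{The limit of $Z(0,\cdot)$.} Let $\m'$ be a cubic
monomial with two factors indexed by $Pn$ and $Pn'$, where
$n,n'\in\Lambda$. Up to sign, $P^{-2}\mathcal E(\m')$ is one of
\[
2n\cdot n',\qquad |n|^2+|n'|^2+|n+n'|^2,\qquad
2n\cdot(n-n'),\qquad 2n'\cdot(n-n').
\]
The last two occur only when $n\neq n'$, since the third index of
$\m'$ is nonzero. By \eqref{gen}, we get $|D(\m')|\gtrsim P^2$. So the
double sum in \eqref{quartic} contributes $O(P^{-2})$ to each
coefficient of $Z(0,\cdot)$.

When $z$ is supported in $P\Lambda$, \eqref{bog} gives
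$w=z+O(P^{-2}\|z\|_{\ell^1})$. By \eqref{taylor}, the terms of $H_4$
with two factors $v$ and two factors $\bar v$ are those of
$G_{22}\int|z|^4+\beta(\int|z|^2)^2$, up to errors $O(P^{-2})$ in the
coefficients. The normal part of this expression is $Q(v)$. This
proves the third property.\vspace{0.2cm}

{\bf Step 3.} \emph{The frequency shifts.} We claim that
\begin{equation}\label{shift}
\lim_{P\to\infty}\frac{\partial\omega_{Pn_{j'}}}{\partial I_j}(0)
=\tau_j+\gamma_j\delta_{jj'},\qquad
\gamma_j=\frac{4G_{21}^2\kappa_{e_j}^2}{b},
\end{equation}
where $\tau_j$ does not depend on $j'$. Put $e=e_j$ and $k=Pn_{j'}$.
The derivative in \eqref{shift} is the coefficient of $|z_e|^2|z_k|^2$
in \eqref{quartic}.

To find the contribution of $H_4$, substitute
\[
w=\kappa_e^+z_ee^{ie\cdot x}+\kappa_e^-\bar z_ee^{-ie\cdot x}
+\kappa_k^+z_ke^{ik\cdot x}+\kappa_k^-\bar z_ke^{-ik\cdot x}
\]
in \eqref{taylor}. The coefficient of $|z_e|^2|z_k|^2$ is a fixed
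polynomial in $\kappa_e^\pm$ and $\kappa_k^\pm$. It therefore has a
limit $\tau_j$ that is independent of $j'$.

In the double sum, $\m$ cannot contain both $z_e$ and $\bar z_e$, or
both $z_k$ and $\bar z_k$, because its third index would be zero.
Hence only pairs $(\m,\bar\m)$ contribute, where $\m$ or $\bar\m$ is
one of
\[
\m_+=z_kz_e\bar z_{k+e},\qquad \m_-=z_k\bar z_e\bar z_{k-e},\qquad
z_kz_ez_{-k-e},\qquad z_k\bar z_ez_{e-k}.
\]
The last two have divisors of order $P^2$ and do not affect the limit.
The two terms of \eqref{quartic} formed with $\m_\pm$ and $\bar\m_\pm$
add up to
\[
-\frac{|c_{\m_\pm}|^2}{D(\m_\pm)}\,i\{\m_\pm,\bar\m_\pm\}.
\]
The coefficient of $|z_e|^2|z_k|^2$ in $i\{\m_\pm,\bar\m_\pm\}$ is
$-1$. So their contribution is $|c_{\m_\pm}|^2/D(\m_\pm)$.

We have $\kappa_e^++\kappa_e^-=\kappa_e$, while $\kappa^+\to1$ and
$\kappa^-\to0$ at the indices $k$ and $k\pm e$. The formula for $H_3$
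then gives
\[
c_{\m_\pm}\to2G_{21}\kappa_e .
\]
Also, by \eqref{Omega},
\[
D(\m_\pm)=\pm\Omega(e)-|e|^2\mp2k\cdot e+o(1).
\]
If $j'\neq j$, then $k\cdot e=Pq_j\,n_{j'}\cdot n_j^\perp$ tends to
infinity in modulus by \eqref{gen}, and the contribution tends to
zero. If $j'=j$, then $k\cdot e=0$. Since
$\Omega(e)^2-|e|^4=2b|e|^2$, the contribution tends to
\[
4G_{21}^2\kappa_e^2\Big(\frac1{\Omega(e)-|e|^2}
-\frac1{\Omega(e)+|e|^2}\Big)=\frac{4G_{21}^2\kappa_e^2}{b}.
\]
This proves \eqref{shift}. By \eqref{G}, each $\gamma_j$ is nonzero
and has the sign of $b$.\vspace{0.2cm}

{\bf Step 4.} \emph{Solution of \eqref{tune}.} We look for $I^*$ and
$\theta$ in the form
\[
I^*=P^{-2}Y,\qquad\theta=b+P^{-2}\Big(b+\sum_j\tau_jY_j\Big).
\]
By \eqref{Omega}, \eqref{f} and \eqref{shift}, multiplying
\eqref{tune} by $P^2$ turns it into
\[
\gamma_jY_j=b+\frac{b^2}{2|n_j|^2}+\Psi_{P,j}(Y),\qquad 1\leq j\leq J.
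\]
Here $\Psi_P$ is a polynomial map that tends to zero uniformly on
bounded sets as $P\to\infty$. The number $b+b^2/(2|n_j|^2)$ is nonzero
and has the sign of $b$. Therefore the system with $\Psi_P=0$ has a
solution $Y^0\in(0,\infty)^J$. Fix a closed ball centered at $Y^0$ and
contained in $(0,\infty)^J$. For large $P$, the map
$Y\mapsto(Y_j^0+\gamma_j^{-1}\Psi_{P,j}(Y))_j$ sends this ball into
itself, so it has a fixed point by Brouwer's theorem. This proves the
last property and completes the proof of Proposition \ref{nf}.\qed

\section{Proof of Theorem \ref{thm}}

We work under the reductions of Section 2.1. By \eqref{dist},
\eqref{bog} and \eqref{equiv}, there is $C_1\geq1$, depending only on
$s$, such that the function $u$ corresponding to $\Phi(z)$ satisfies
\begin{equation}\label{C1}
C_1^{-1}\|z\|_s\leq\dist_{H^s}(u,\mathcal O)\leq C_1\|z\|_s .
\end{equation}
Apply Lemma \ref{cascade} with $M'=4C_1^2M$ to obtain $\Lambda$, $a$
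and $T_0$. Then apply Proposition \ref{nf}.

Let $P$ be large and let
\begin{equation}\label{eps}
P^{-s-1}\leq\epsilon\leq P^{-1},\qquad T=\epsilon^{-2}T_0 .
\end{equation}
Let $z(t)$ be the smooth solution for the Hamiltonian \eqref{normal}
with data
\[
z_{e_j}(0)=\sqrt{I_j^*},\qquad v_n(0)=\epsilon a_n(0),\qquad
z_k(0)=0\quad(k\ \text{exterior}).
\]
Denote by $\zeta(t)$ the $\ell^1$ norm of the exterior part of $z(t)$,
and define $\tilde a$ by
\[
v_n(t)=\epsilon\,e^{-i(P^2|n|^2+\theta)t}\,\tilde a_n(\epsilon^2t).
\]
We claim that $z$ exists on $[0,T]$ and that, uniformly in $\epsilon$
satisfying \eqref{eps},
\begin{equation}\label{claim}
\sup_{[0,T]}\|z\|_{\ell^1}\lesssim P^{-1},\qquad
\sup_{[0,T_0]}|\tilde a-a|\to0\quad\text{as }P\to\infty .
\end{equation}

We use a continuity argument. Consider an interval
$[0,t_*]\subset[0,T]$ on which $z$ exists and
\begin{equation}\label{boot}
\zeta(t)\leq\epsilon^{5/2},\qquad |I(t)-I^*|\leq\epsilon^{5/2},\qquad
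|\tilde a(\epsilon^2t)-a(\epsilon^2t)|\leq1 .
\end{equation}
On this interval $|v|\lesssim\epsilon$, $|I|\lesssim P^{-2}$ and
$\|z\|_{\ell^1}\lesssim P^{-1}$. By \eqref{r} and \eqref{eps},
\[
\|\partial_{\bar z}R\|_{\ell^1}\lesssim P^{-r}\leq\epsilon^5 .
\]
We estimate $\partial_{\bar z}U$ by the multilinear form of
\eqref{poly}, treating the three possibilities in \eqref{negl} in
turn. This bounds the $\ell^1$ norm of $\partial_{\bar z}(U+R)$ by a
constant times
\begin{equation}\label{err}
\begin{aligned}
&\epsilon^5+\epsilon^2\zeta+\zeta^2
&&\text{on the exterior modes},\\
&\epsilon^5+\epsilon^2\zeta^2+\zeta^3\lesssim\epsilon^5
&&\text{on }\mathcal A,\\
&\epsilon^4+\epsilon\zeta^2+\zeta^3\lesssim\epsilon^4
&&\text{on }P\Lambda .
\end{aligned}
\end{equation}

For exterior $k$, the equation is
$i\dot z_k=\omega_k(I)z_k+\partial_{\bar z_k}(U+R)$, and $\omega_k(I)$
is real. Since $\zeta\leq\epsilon^2$, the first line of \eqref{err}
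gives
\[
\zeta(t)\lesssim\int_0^t\big(\epsilon^5+\epsilon^2\zeta(t')\big)\,dt'.
\]
As $\epsilon^2t\leq T_0$, Gronwall's inequality yields
$\zeta\lesssim\epsilon^3$.

Each $I_j$ Poisson commutes with the first three terms of
\eqref{normal}. The second line of \eqref{err} therefore gives
$|\dot I|\lesssim\epsilon^5$, and hence $|I-I^*|\lesssim\epsilon^3$.

It follows from \eqref{tune} that
$\omega_{Pn}(I)=P^2|n|^2+\theta+O(\epsilon^3)$. With the third line of
\eqref{err}, we obtain
\[
i\dot v_n=(P^2|n|^2+\theta)v_n+\partial_{\bar v_n}Z(I,v)
+O(\epsilon^4).
\]
The polynomial $Z$ contains only resonant quadruples, so it is
invariant under $v_n\mapsto e^{-i(P^2|n|^2+\theta)t}v_n$. In the slow
time $\epsilon^2t$, the equation becomes
\[
i\dot{\tilde a}=\partial_{\bar v}Z(I,\tilde a)+O(\epsilon)
=\partial_{\bar a}Q(\tilde a)+o(1).
\]
Here we used $|I|\lesssim P^{-2}$ and the convergence of $Z(0,\cdot)$
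to $Q$. Since $\tilde a(0)=a(0)$ and the slow time is at most $T_0$,
Gronwall's inequality gives $|\tilde a-a|=o(1)$.

For large $P$, all three bounds in \eqref{boot} have been strictly
improved. Moreover $z$ stays well inside the ball in which solutions
can be continued. Thus we may take $t_*=T$, and \eqref{claim}
follows.\vspace{0.2cm}

It remains to choose the parameters. Let $A\geq2C_1$ be a large
constant depending on $M$, and set
\[
P=\lceil A/\delta\rceil,\qquad\epsilon=\frac{\delta}{2C_1}P^{-s}.
\]
Then $P\geq A$, and \eqref{eps} holds because $\delta\geq2C_1/P$. The
auxiliary modes do not depend on $P$ and $|I^*|\lesssim P^{-2}$. For
large $A$ we therefore have
\[
\|z(0)\|_s\leq\epsilon P^s+CP^{-1}
\leq\frac{\delta}{2C_1}+\frac{C\delta}{A}\leq\frac{\delta}{C_1}.
\]
By \eqref{claim}, again for large $A$,
\[
\|z(T)\|_s\geq\epsilon P^s\|\tilde a(T_0)\|_s
\geq\frac{\delta}{2C_1}\cdot\frac{M'}2=C_1M\delta .
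\]
Through $\Phi$, \eqref{bog} and \eqref{red}, the curve $z(t)$ gives a
smooth solution $u$ of \eqref{nls} of mass $\rho$. The first two
inequalities in \eqref{main} follow from \eqref{C1}. The third follows
from
\[
T=4C_1^2T_0\,\delta^{-2}P^{2s}\leq4C_1^2T_0(2A)^{2s}\delta^{-2s-2}.
\]
Finally, with $\vartheta(t)$ as in \eqref{red}, the first bound in
\eqref{claim} gives
\[
\|u(t)-\sqrt\rho\,e^{i\vartheta(t)}\|_{L^\infty}\leq CP^{-1}\leq\delta
\]
when $A$ is large. This proves Theorem \ref{thm}.\qed\vspace{0.2cm}

\begin{proof}[Proof of Corollary \ref{cor}]
Take the solution just constructed, with $k_0=0$, a small $\delta'$ in
place of $\delta$, and $M=K'/\delta'$ for a large $K'$. The function
$W=e^{-i\vartheta}u-\sqrt\rho$ satisfies
\[
\|W(0)\|_{H^s}\leq\delta',\qquad\|W(T)\|_{H^s}\geq K',\qquad
\sup_t\|W(t)\|_{L^\infty}\leq\delta' .
\]
Write $\sqrt\rho+W=\sqrt\varrho\,e^{i\varphi}$ with $\varphi$ small.
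By the Madelung transformation, $\varrho$ and $V=2\nabla\varphi$ solve
\eqref{qe}. The map $W\mapsto(\varrho-\rho,\varphi)$ is a smooth
diffeomorphism near the origin of $\R^2$ and fixes the origin. Moser's
composition estimate, applied to this map and to its inverse, shows
that $\|W\|_{H^s}$ is comparable to
$\|\varrho-\rho\|_{H^s}+\|\varphi\|_{H^s}$. The constants are
independent of $\delta'$ and $K'$. Since
\[
\|V\|_{H^{s-1}}\lesssim\|\varphi\|_{H^s}
\lesssim\|V\|_{H^{s-1}}+\|\varphi\|_{L^\infty}
\]
with absolute constants, it suffices to take $\delta'$ small and $K'$
large.
\end{proof}

\end{document}
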